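\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kw}{\mathbb{H}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\Halg}{H_{\mathrm{alg}}}
\newcommand{\Hreg}{H_{\mathrm{reg}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\tr}{\operatorname{tr}}
\setlist[enumerate,1]{label={\upshape(\arabic*)}}

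\begin{document}
\title{Regulous vector bundles and Stiefel--Whitney classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a topological vector bundle of constant rank on a compact affine regulous variety admits a regulous structure if and only if its Stiefel--Whitney classes are regulous. On a nonsingular variety this means that they are algebraic. The classifying map can be chosen of any finite differentiability class, with values in a Grassmannian of optimal size. We deduce a conjecture of Kucharz on multiples of vector bundles. We also characterize the maps into spheres that can be approximated by regulous maps. For noncompact varieties we show that the criterion fails, but that every vector bundle of constant rank becomes regulous after multiplication by a power of $2$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\F$ be $\R$, $\C$ or $\Kw$, and put $d(\F)=\dim_\R\F$. The main theorem of Kucharz and Zieli\'nski \cite[Theorem 4.14]{KZ} says that every regulous $\F$-vector bundle on an affine regulous variety $X$ is induced by a regulous map from $X$ into the Grassmannian of $\F^n$, for some $n$. Regulous vector bundles are therefore the stratified-algebraic vector bundles of Kucharz and Kurdyka \cite{KK}. The theorem does not tell which topological vector bundles are induced by such maps, and \cite{KZ} poses this as a problem. We solve the problem for compact $X$. Our main result, Theorem \ref{main}, states that a topological $\F$-vector bundle of rank $r$ admits a regulous structure exactly when its Stiefel--Whitney classes are regulous. For nonsingular $X$ this means that they are algebraic. Moreover, the classifying map can be taken of class $\sC^k$ for any finite $k$, and with the optimal value $n=r+\lfloor\dim X/d(\F)\rfloor$. This last refinement holds for all regulous vector bundles, whether $X$ is compact or not (Theorem \ref{sharp}).

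The obstruction given by characteristic classes goes back to \cite{KK}. Sufficient conditions were known for certain bundles of rank at most $2$ and on products of homotopy spheres \cite{KK,Ku16}, and in low dimensions \cite{Ku15,KK2}. Kucharz \cite{Ku15} conjectured that, on a compact variety $X$, the sum of $2^a$ copies of any $\F$-vector bundle of constant rank admits a regulous structure as soon as $2^ad(\F)\geq\dim X$. This was proved for $\dim X\leq5$ in \cite{Ku15}. In \cite{KK2} it was proved for $\dim X\leq7$, and up to a factor $4$ for $\dim X=8$; in higher dimensions even the existence of a regulous multiple was left open. Corollary \ref{multiples} gives the conjecture in full, and Corollary \ref{tori} answers a question of \cite{KK} on tori. The situation is different for algebraic vector bundles. There the Stiefel--Whitney classes suffice in dimension at most $3$ but not in dimension $4$ (see Wang \cite{Wa}), and further obstructions occur already on products of two spheres (see Banecki \cite{Ba}).

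Regulous cohomology classes are defined in Section 1. Sections 2 and 3 lead to Theorem \ref{approx}, a cohomological criterion for approximating maps into Grassmannians and spheres by regulous maps. We first make the map regular on another algebraic model of its domain, by the Nash--Tognoli theorem. The key step, Lemma \ref{norm}, uses a norm form to return from that model to a blowup of the original variety. Vector bundles are treated in Section 4. In Section 5 we drop compactness. The criterion then fails (Proposition \ref{example}), but the sum of $2^N$ copies of any bundle of constant rank is still regulous for large $N$ (Theorem \ref{noncompact}). We do not obtain an exact criterion in the noncompact case.

We follow the terminology of \cite{BCR,KZ}. All varieties are affine, topological terms refer to the Euclidean topology, and homology and cohomology have coefficients in $\mathbb{Z}/2$. An affine regulous variety is identified with a closed, Zariski constructible subset of some $\R^m$. A map on a constructible set is regulous if it is continuous, and regular on each member of a finite partition into Zariski locally closed sets. We write $\sZ(f)$ for the zero set of a function $f$. For a vector bundle $\xi$, we write $j\xi$ for the direct sum of $j$ copies of $\xi$, and $\xi_\R$ for the underlying $\R$-vector bundle.

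\section{Regulous cohomology classes}

Let $V$ be a compact nonsingular real algebraic variety. A homology class of $V$ is \emph{algebraic} if it is a sum of fundamental classes of Zariski closed subsets. Such classes are preserved by regular maps and by cross products. Their Poincar\'e duals form a graded subring $\Halg^*(V)$ of $H^*(V)$. These subrings are preserved by pullback under regular maps, and they contain the Stiefel--Whitney classes of all algebraic vector bundles, in particular of the tangent bundle. See \cite{BH} and \cite[Sections 11.3, 12.4]{BCR}.

\begin{definition}
Let $X$ be an affine regulous variety. A class $u\in H^*(X)$ is \emph{regulous} if $\varphi^*u\in\Halg^*(V)$ for every regulous map $\varphi\colon V\to X$ from a compact irreducible nonsingular real algebraic variety.
\end{definition}

The regulous classes form a graded subring $\Hreg^*(X)$, and they are preserved by pullback under regulous maps. For compact $X$, finitely many maps $\varphi$ suffice to detect them.

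\begin{notation}\label{strata}
Let $X\subset\R^m$ be a compact affine regulous variety. Partition $X$ into irreducible nonsingular Zariski locally closed sets $S_1,\ldots,S_t$. Resolve the singularities of the Zariski closure of $S_j$ in $\PP^m(\R)$, as in \cite{Hi}. This gives a compact irreducible nonsingular variety $V_j$ and a regular map $\pi_j\colon V_j\to\PP^m(\R)$ which is an isomorphism over $S_j$. The set $\pi_j^{-1}(S_j)$ is dense in $V_j$, so $\pi_j$ maps $V_j$ into $X$.
\end{notation}

\begin{prop}\label{test}
With Notation \ref{strata}, a class $u\in H^*(X)$ is regulous if and only if $\pi_j^*u\in\Halg^*(V_j)$ for all $j$. In particular:
\begin{enumerate}
\item If $X$ is a nonsingular real algebraic variety, then $\Hreg^*(X)=\Halg^*(X)$.
\item Every class of degree at least $\dim X$ is regulous.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that the classes $\pi_j^*u$ are algebraic, and let $\varphi\colon V\to X$ be as in the definition. On some nonempty Zariski open set, $\varphi$ is a regular map into a single stratum $S_j$. Resolve the indeterminacy of $\pi_j^{-1}\circ\varphi$. We get a compact irreducible nonsingular variety $V'$, a birational regular map $\rho\colon V'\to V$, and a regular map $\psi\colon V'\to V_j$ with $\varphi\circ\rho=\pi_j\circ\psi$. Thus $\rho^*\varphi^*u$ is algebraic. So is $\varphi^*u$, since
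$$\varphi^*u\cap[V]=\rho_*(\rho^*\varphi^*u\cap[V']).$$
For (1), take the irreducible components of $X$ as strata. For (2), note that $\dim V_j\leq\dim X$ and that all classes in $H_0(V_j)$ are algebraic.
\end{proof}

\section{Maps into Grassmannians and spheres}

\subsection{The target varieties}
In Sections 2 and 3, $Y$ is one of the following algebraic subsets of a Euclidean space $E$:
\begin{enumerate}
\item the Grassmannian $\G_r(\F^n)$, viewed as the set of orthogonal projections of rank $r$ in the space $E$ of self-adjoint $\F$-linear operators on $\F^n$, with the Hilbert--Schmidt norm;
\item the unit sphere $\Sp^p$ in $E=\R^{p+1}$, where $p\geq1$.
\end{enumerate}
The ring $H^*(\G_r(\F^n))$ is generated by the Stiefel--Whitney classes of $\gamma_r(\F^n)_\R$, where $\gamma_r(\F^n)$ is the tautological bundle. Hence $H^*(Y)=\Halg^*(Y)$ in both cases.

\begin{lemma}\label{Phi}
There exist polynomials $P_1,\ldots,P_s$ on $E$ vanishing on $Y$, polynomial maps $\Psi_i\colon E\times E\to E$, and a polynomial $Q\geq0$ on $E\times E$ with $Q(y,y)>0$ for $y\in Y$, such that
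$$\Phi(a,y):=a+\sum_{i=1}^sP_i(a)\frac{\Psi_i(a,y)}{Q(a,y)}$$
belongs to $Y$ whenever $a\in E$, $y\in Y$ and $Q(a,y)\neq0$.
\end{lemma}

\begin{proof}
For the Grassmannian, put
$$q(a,y)={\det}_\R(ya^2y+1-y),\qquad\Phi_0(a,y)=ay(ya^2y+1-y)^{-1}ya.$$
If $y\in Y$, then $q(a,y)\neq0$ exactly when $a$ is injective on $y(\F^n)$. In that case $\Phi_0(a,y)$ is the orthogonal projection onto $a(y(\F^n))$. For the sphere, put
$$q(a,y)=|a+y|^2,\qquad\Phi_0(a,y)=\frac{2\langle y,a+y\rangle}{|a+y|^2}(a+y)-y.$$
This is the reflection of $y$ in the line $\R(a+y)$.

In both cases $q\Phi_0$ is a polynomial map. If $y\in Y$ and $q(a,y)\neq0$, then $\Phi_0(a,y)\in Y$, and $\Phi_0(a,y)=a$ when also $a\in Y$. So the polynomial map $q^2(\Phi_0-a)$ vanishes on $Y\times Y$. If the $P_i$ generate the ideal of $Y$, then the $P_i(a)$ and $P_i(y)$ generate the ideal of $Y\times Y$. Hence $q^2(\Phi_0-a)=\sum P_i(a)\Psi_i(a,y)$ on $E\times Y$ for suitable $\Psi_i$, and we take $Q=q^2$.
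\end{proof}

Since $Y$ is compact, there are $c,\delta_0>0$ such that $\Phi(a,y)$ is defined and
\begin{equation}\label{estimate}
|\Phi(a,y)-a|\leq c\dist(a,Y)\quad\text{whenever }y\in Y\text{ and }|a-y|\leq\delta_0.
\end{equation}

\subsection{Changing the algebraic model}
Let $T$ be a compact nonsingular real algebraic variety. An unoriented bordism class of $T$ is \emph{algebraic} if it is represented by a regular map from a compact nonsingular variety. We need the following form of the Nash--Tognoli theorem, due to Akbulut--King and Benedetti--Tognoli; see \cite[Theorem 2.8.4]{AK}.

\begin{theorem}\label{NT}
Let $F\colon M\to T$ be a $\sC^\infty$ map from a closed manifold, with algebraic bordism class. Then there exist a compact nonsingular real algebraic variety $W$, a diffeomorphism $\theta\colon M\to W$ and a regular map $G\colon W\to T$ such that $G\circ\theta$ is arbitrarily close to $F$ in the $\sC^\infty$ topology.\qed
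\end{theorem}

It is known that algebraicity of a bordism class can be tested in homology, cf.\ \cite{Ku26}. We include the argument for the case that we need.

\begin{lemma}\label{bordism}
Let $V$ be a compact irreducible nonsingular real algebraic variety, and let $f\colon V\to Y$ be a $\sC^\infty$ map with $f^*(H^*(Y))\subset\Halg^*(V)$. Then the bordism class $\beta$ of $(\mathrm{id},f)\colon V\to V\times Y$ is algebraic.
\end{lemma}

\begin{proof}
Put $T=V\times Y$. A monomial $\omega$ in Stiefel--Whitney classes defines an additive bordism invariant
$$\omega[F\colon M\to T]=F_*(\omega(M)\cap[M])\in H_*(T).$$
It sends algebraic bordism classes to algebraic homology classes. Let $\{b\}$ be a homogeneous basis of $H^*(Y)$, and $\{b^\vee\}$ the dual basis of $H_*(Y)$. Then
$$\omega(\beta)=\sum_b\big((f^*b\cup\omega(V))\cap[V]\big)\times b^\vee,$$
so $\omega(\beta)$ is algebraic for every $\omega$.

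Extend a homogeneous basis of the algebraic homology of $T$ to a homogeneous basis $\{z_i\}$ of $H_*(T)$, and let $J$ index the added elements. Represent $z_i$ by a map $F_i\colon N_i\to T$ from a closed manifold. For $i\notin J$, resolution of singularities lets us take a regular map from a nonsingular variety. By \cite[Section 17]{CF},
$$\beta=\sum_i\,[M_i\times N_i\to N_i\xrightarrow{F_i}T]$$
for some closed manifolds $M_i$. Every closed manifold is cobordant to a nonsingular real algebraic variety \cite{Mi}, so the terms with $i\notin J$ are algebraic. Let $\beta'$ be the sum of the other terms. All the classes $\omega(\beta')$ are algebraic.

Suppose that $M_i$ is not a boundary for some $i\in J$, and let $e$ be the largest value of $\dim N_i$ for such $i$. For $\omega$ of degree $\dim V-e$ we get
$$\omega(\beta')=\sum_{i\in J,\ \dim N_i=e}\langle\omega(M_i),[M_i]\rangle\,z_i.$$
This class is algebraic, so its coefficients vanish. By Thom's theorem all the $M_i$ in this sum are boundaries, which is a contradiction. Hence $\beta'=0$.
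\end{proof}

\subsection{Descent by norms}
The inverse of a regular diffeomorphism is in general not rational. The next lemma serves as a substitute. Field extensions of the kind that appear in its proof are studied, for other purposes, in \cite{FMQ}.

\begin{lemma}\label{norm}
Let $\sigma\colon W\to V$ be a regular map of compact nonsingular real algebraic varieties which is a diffeomorphism, with $V$ irreducible. Let $v_1,\ldots,v_r\colon W\to\R^N$ be regular maps, each nonzero on a dense set. Then there exist a compact irreducible nonsingular variety $V'$, a birational regular map $\rho\colon V'\to V$, and continuous maps $\ell_i\colon V'\to\PP^{N-1}(\R)$ such that:
\begin{enumerate}
\item $\ell_i(z)=\R\,v_i(\sigma^{-1}(\rho(z)))$ for all $z$ in a dense open subset of $V'$;
\item each $\ell_i$ is a uniform limit of regular maps.
\end{enumerate}
\end{lemma}

\begin{proof}
Every irreducible component of $W$ has the dimension of $V$ and has Zariski dense image in $V$. So the ring $L$ of rational functions on $W$ is a product of finite extensions of $K=\R(V)$. Let $\mu=\dim_KL$ and let $T=(T_1,\ldots,T_N)$ be variables. The norm
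$$F_i=\mathrm{N}_{L/K}(\langle v_i,T\rangle)\in K[T]$$
is a form of degree $\mu$, where $\langle v,T\rangle$ is the linear form with coefficient vector $v$.

For $x$ in a suitable nonempty Zariski open set $U\subset V$, the complexification of $\sigma$ has exactly $\mu$ points $w$ over $x$, the maps $v_i$ are defined and nonzero at these points, and $F_i(x)=\prod_w\langle v_i(w),T\rangle$. Exactly one of the points $w$ is real, and the others come in conjugate pairs. Therefore
\begin{equation}\label{factor}
F_i(x)=\langle v_i(\sigma^{-1}(x)),T\rangle\,R_{i,x}(T)\quad\text{for }x\in U,
\end{equation}
where $R_{i,x}$ is a nonzero form that is nonnegative on $\R^N$.

Fix a norm on the space of real forms of degree $\mu-1$, and let $\Sigma$ be the compact set of nonnegative forms of norm $1$. Let $\PP$ be the projective space of real forms of degree $\mu$. Consider the continuous map
$$\iota\colon\PP^{N-1}(\R)\times\Sigma\to\PP,\qquad(\R v,R)\mapsto\R\,\langle v,T\rangle R.$$
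A real linear factor of a nonnegative form has even multiplicity. Hence $\langle v,T\rangle$ is, up to a scalar, the only real linear factor of $\langle v,T\rangle R$ of odd multiplicity. It follows that $\iota$ is injective, so it is a homeomorphism onto a closed set $\Omega\subset\PP$. Let $\lambda\colon\Omega\to\PP^{N-1}(\R)$ be the first component of $\iota^{-1}$. The formula $v\mapsto\langle v,T\rangle R$ identifies $\lambda^*\gamma_1(\R^N)$ with the restriction to $\Omega$ of the tautological line bundle of $\PP$.

By \cite{Hi}, we can choose $\rho\colon V'\to V$ so that all the rational maps $z\mapsto\R F_i(\rho(z))$ extend to regular maps $G_i\colon V'\to\PP$. The set $\rho^{-1}(U)$ is dense in $V'$, so $G_i(V')\subset\Omega$ by \eqref{factor}. The maps $\ell_i=\lambda\circ G_i$ are continuous and satisfy (1). The line bundle $\ell_i^*\gamma_1(\R^N)$ is isomorphic to the pullback of the tautological bundle by $G_i$, which is algebraic. By \cite[Theorem 13.3.1]{BCR}, this implies (2).
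\end{proof}

\begin{prop}\label{generic}
Let $V$ be a compact irreducible nonsingular real algebraic variety, and let $f\colon V\to Y$ be a continuous map with $f^*(H^*(Y))\subset\Halg^*(V)$. For every $\delta>0$ there exist a nonempty Zariski open set $U\subset V$ and a regular map $g\colon U\to Y$ with $|g-f|<\delta$ on $U$.
\end{prop}

\begin{proof}
We may assume that $f$ is of class $\sC^\infty$. By Lemma \ref{bordism}, Theorem \ref{NT} applies to $(\mathrm{id},f)$. It yields a regular map $(\sigma,h)\colon W\to V\times Y$ such that $\sigma$ is a diffeomorphism and $h\circ\sigma^{-1}$ is as close to $f$ as we wish. It suffices to find a birational regular map $\rho\colon V'\to V$ for which $h'=h\circ\sigma^{-1}\circ\rho$ is a uniform limit of regular maps.

Let $Y=\G_r(\F^n)$. Apply the projections $h(w)$ to $r$ generic constant vectors, and orthogonalize without normalizing, clearing denominators. This gives regular maps $v_1,\ldots,v_r\colon W\to\F^n$ whose values form an orthogonal $\F$-basis of the subspace $h(w)$ for $w$ in a dense open set. Apply Lemma \ref{norm} with $\R^N=\F^n$. The $\F$-lines $\F\ell_i(z)$ are mutually orthogonal and have sum $h'(z)$ on a dense set, hence on all of $V'$. If $\ell_i'$ are regular maps close to the $\ell_i$, then $z\mapsto\sum_i\F\ell_i'(z)$ is a regular map into $Y$ close to $h'$.

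Let $Y=\Sp^p$. Choose $e\in\Sp^p$ such that $v_1=h+e$ is nonzero on a dense set, and apply Lemma \ref{norm}. The point $h'(z)$ is the reflection of $e$ in the line $\ell_1(z)$, on a dense set and hence everywhere. Replacing $\ell_1$ by a nearby regular map completes the proof.
\end{proof}

We pass from Zariski open sets to the whole variety by induction on dimension, in the manner of \cite[Section 5]{KK} and \cite[Lemma 6.7]{KZ}.

\begin{prop}\label{continuous}
Let $X$ be a compact affine regulous variety. Every continuous map $f\colon X\to Y$ with $f^*(H^*(Y))\subset\Hreg^*(X)$ is a uniform limit of regulous maps from $X$ into $Y$.
\end{prop}

\begin{proof}
We use induction on $\dim X$, starting with $X=\emptyset$. Let $0<\delta<\delta_0/3$. Apply Proposition \ref{generic} to $f\circ\pi_j$, for each stratum $S_j$ of top dimension in Notation \ref{strata}. We obtain a closed constructible set $A\subset X$ with $\dim A<\dim X$, and a regulous map $g\colon X\setminus A\to Y$ with $|g-f|<\delta$. (We include in $A$ the smaller strata and all points of $X$ lying in the Zariski closures of two different strata.)

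By the induction hypothesis, there is a regulous map $g_0\colon A\to Y$ with $|g_0-f|<\delta$. By Tietze's theorem, $g_0$ extends to a continuous map $X\to E$ within $\delta$ of $f$. According to \cite[Lemma 6.3]{KZ}, a continuous function on $X$ that is regulous on $A$ is a uniform limit of regulous functions that agree with it on $A$. So there is a regulous map $a\colon X\to E$ with $a|_A=g_0$ and $|a-f|<2\delta$. Define $h\colon X\to Y$ by
$$h=\Phi(a,g)\text{ on }X\setminus A,\qquad h=a\text{ on }A.$$
By \eqref{estimate}, $|h-a|\leq c\dist(a,Y)$ on $X$. The right-hand side vanishes on $A$, so $h$ is continuous, and hence regulous. Finally, $|h-f|\leq2(c+1)\delta$.
\end{proof}

\section{Differentiable regulous maps}

Let $k$ be a nonnegative integer. A map on an open constructible subset of $\R^m$ is \emph{$k$-regulous} if it is regulous and of class $\sC^k$. If $X\subset\R^m$ is an affine regulous variety, a map $X\to Y$ is \emph{$k$-regulous} if it is the restriction of a $k$-regulous map $\R^m\to E$. We use three standard facts.
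\begin{enumerate}[label={\upshape(\Alph*)}]
\item Every closed constructible set $C\subset\R^m$ is the zero set of a $k$-regulous function $\phi_C$ on $\R^m$ \cite[Section 6]{FHMM}.
\item Let $\psi$ be $k$-regulous on an open constructible set $O$, and let $g$ be $k$-regulous on $O\setminus\sZ(\psi)$. For large $M$, the extension of $\psi^Mg$ by zero is $k$-regulous on $O$. This follows from \cite[Proposition 2.6.4]{BCR}, applied to $g$ and its derivatives.
\item Let $O=\R^m\setminus C$, with $C$ as in (A). A continuous semialgebraic function on a closed semialgebraic subset of $O$ is bounded by a positive $k$-regulous function on $O$. Indeed, by \cite[Proposition 2.6.2]{BCR} on the graph of $1/\phi_C$, it is bounded by a power of $2+|x|^2+\phi_C^{-2}$.
\end{enumerate}

\begin{prop}\label{smoothing}
Let $X\subset\R^m$ be an affine regulous variety, not necessarily compact. Every regulous map $f\colon X\to Y$ is a uniform limit of $k$-regulous maps from $X$ into $Y$.
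\end{prop}

\begin{proof}
We may assume that $k\geq1$. We use induction on $\dim X$, starting with $X=\emptyset$. Fix a small $\delta>0$.

Let $V$ be the Zariski closure of $X$. Choose a Zariski closed set $W\subset V$ with $\dim W<\dim X$, such that $V\setminus W\subset X$ and $f$ is regular on $V\setminus W$. Put $A=X\cap W$ and $O=\R^m\setminus A$. Extend $f|_{V\setminus W}$ to a regular map $\R^m\setminus W\to E$, and multiply it by a high power of $\phi_W^2/(\phi_W^2+\phi_X^2)$, as in the extension arguments of \cite{KN}. By (B), this gives a $k$-regulous map $F\colon O\to E$ equal to $f$ on $X\setminus A$. If $A=\emptyset$ we are done, so assume $A\neq\emptyset$.

By the induction hypothesis, there is a $k$-regulous map $g\colon\R^m\to E$ with $g(A)\subset Y$ and $|g-f|<\delta$ on $A$. By (A) and (C), there is a $k$-regulous function $\psi$ on $\R^m$ such that $\sZ(\psi)=A$ and $\psi^2\geq|g-f|/\delta$ on the set $\{x\in X:|g-f|\geq\delta\}$. For large $M$, the map
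$$a=g+\frac{\psi^{2M}}{1+\psi^{2M}}(F-g)$$
is $k$-regulous on $\R^m$, by (B). It satisfies $a(A)\subset Y$, and on $X$ we have
$$|a-f|=\frac{|g-f|}{1+\psi^{2M}}<\delta.$$

Next we apply Newton's iteration. Define $\nu\colon E\to E$ by $\nu(e)=3e^2-2e^3$ for the Grassmannian, and by $\nu(e)=(3-|e|^2)e/2$ for the sphere. For $e$ near $Y$, the points $e$ and $\nu(e)$ have the same nearest point in $Y$, and $\dist(\nu(e),Y)$ is at most a constant times $\dist(e,Y)^2$. Hence, on a neighborhood of $Y$ that does not depend on $j$, the iterates $\nu^j$ satisfy
\begin{equation}\label{newton}
|\nu^j(e)-e|\leq2\dist(e,Y),\qquad\dist(\nu^j(e),Y)\leq c_j\dist(e,Y)^{2^j}
\end{equation}
for some constants $c_j$. Put $a_j=\nu^j\circ a$.

The set
$$B=\{x\in O:|a(x)-F(x)|\geq\delta\text{ or }\dist(F(x),Y)\geq\delta\}$$
is closed in $O$ and disjoint from $X$. By (A) and (C), there is a $k$-regulous function $\phi$ on $O$ with $\phi=0$ on $X\setminus A$ and $\phi^2\geq1$ on $B$. At each point of $O\setminus B$, both $a_j$ and $F$ lie within $6\delta$ of a common point of $Y$. So, for small $\delta$, the function $Q(a_j,F)+\phi^2$ is bounded below on $O$ by a positive constant. Define
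$$b=a_j+\sum_{i=1}^sP_i(a_j)\,\frac{\Psi_i(a_j,F)}{Q(a_j,F)+\phi^2}\ \text{ on }O,\qquad b=a_j\ \text{ on }A.$$
Then $b=\Phi(a_j,f)$ on $X\setminus A$, and $b=a$ on $A$. Thus $b(X)\subset Y$. By \eqref{estimate} and \eqref{newton}, $|b-f|\leq3(c+1)\delta$ on $X$.

It remains to show that $b$ is of class $\sC^k$ for large $j$. Put $\rho=\dist(\cdot,A)$. The following estimates hold locally near each point of $A$, and concern all derivatives of order $0,\ldots,k$. By \cite[Proposition 2.6.4]{BCR}, the derivatives of $F$ and $\phi$ are $O(\rho^{-M_1})$ for some $M_1$. Each derivative of $\Psi_i(a_j,F)/(Q(a_j,F)+\phi^2)$ is a polynomial, independent of $j$, in the derivatives of $a_j$, $F$, $\phi$ and in the reciprocal of the denominator. It is therefore $O(\rho^{-M_2})$, with $M_2$ independent of $j$ and of the point of $A$.

On the other hand, by \eqref{newton} the polynomial $P_i\circ\nu^j$ vanishes to order at least $2^j$ at every point of $Y$. Also $\dist(a,Y)=O(\rho)$, since $a$ is of class $\sC^1$ and $a(A)\subset Y$. So the derivatives of $P_i(a_j)$ are $O(\rho^{2^j-k})$. If $2^j\geq k+M_2+2$, then the derivatives of $b-a_j$ are $O(\rho^2)$. Hence $b$ is of class $\sC^k$, and so it is $k$-regulous.
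\end{proof}

\begin{theorem}\label{approx}
Let $X\subset\R^m$ be a compact affine regulous variety, $Y$ a Grassmannian $\G_r(\F^n)$ or a sphere $\Sp^p$ with $p\geq1$, and $k$ a nonnegative integer. For a continuous map $f\colon X\to Y$, the following are equivalent:
\begin{enumerate}[label={\upshape(\alph*)}]
\item $f$ is a uniform limit of $k$-regulous maps.
\item $f$ is homotopic to a regulous map.
\item $f^*(H^*(Y))\subset\Hreg^*(X)$.
\end{enumerate}
If $X$ is a nonsingular algebraic set and $f$ is of class $\sC^k$, then the approximation in {\upshape(a)} can be made in the $\sC^k$ topology.
\end{theorem}

\begin{proof}
Nearby maps are homotopic, so (a) implies (b). By Proposition \ref{test}, $H^*(Y)=\Hreg^*(Y)$, so (b) implies (c). Propositions \ref{continuous} and \ref{smoothing} show that (c) implies (a).

For the last assertion, fix a $k$-regulous map $g\colon X\to Y$ with $|g-f|<\delta_0$. Let polynomial maps $a\colon X\to E$ tend to $f$ in the $\sC^k$ topology. Then $\Phi(a,g)$ tends to $\Phi(f,g)=f$ in that topology. The maps $\Phi(a,g)$ are $k$-regulous: to extend them to $\R^m$, add $\phi_X^2$ to the denominator $Q$.
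\end{proof}

\begin{remark}
For nonsingular $X$ and $Y=\Sp^p$, condition (c) says that the generator of $H^p(\Sp^p)$ pulls back to an algebraic class. Earlier results cover the case $\dim X=p$ \cite{Zi} and, in terms of adapted classes, the range $\dim X<2p$ \cite[Theorem 1.9]{Ku24}; see also \cite{Ku26}. For fixed $k\geq1$, the equivalence of approximation by $k$-regulous maps and homotopy to a $k$-regulous map is proved in \cite[Theorem 1.2]{Ku24}, for nonsingular $X$ and more general targets. The case $k=0$ is left open there. We do not claim that our approximating maps are nice in the sense of \cite{Ku24}.
\end{remark}

\section{Vector bundles admitting a regulous structure}

The rank of a regulous vector bundle has level sets that are open, closed and constructible. Each of them is an affine regulous variety, so nothing is lost by considering bundles of constant rank. We begin with a sharp form of \cite[Theorem 4.14]{KZ}.

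\begin{theorem}\label{sharp}
Let $X\subset\R^m$ be an affine regulous variety of dimension $d$, and $\xi$ a regulous $\F$-vector bundle of rank $r$ on $X$. Put $n=r+\lfloor d/d(\F)\rfloor$. For every $k\geq0$ there is a $k$-regulous map $f\colon X\to\G_r(\F^n)$ such that $\xi$ and $f^*\gamma_r(\F^n)$ are isomorphic as regulous vector bundles. In particular, $\xi$ is generated by $n$ global regulous sections. The number $n$ cannot be lowered, for any $d\geq0$ and $r\geq1$.
\end{theorem}

\begin{proof}
By \cite[Theorem 4.14]{KZ}, we may assume that $\xi=f_0^*\gamma_r(\F^N)$ with $f_0$ regulous. The Zariski closure $T$ of the graph of $f_0$ in $\PP^m(\R)\times\G_r(\F^N)$ is a compact variety of dimension $d$. Let $\eta$ be the pullback of $\gamma_r(\F^N)$ to $T$. The space of linear injections $\F^r\to\F^n$ is $(d(\F)(n-r+1)-2)$-connected, hence $(d-1)$-connected. So there is a continuous map $T\to\operatorname{Hom}(\F^N,\F^n)$ whose value at each point is injective on the fiber of $\eta$. By the Weierstrass theorem, this map can be taken regular. Pulling back to $X$, we see that $\xi$ is isomorphic to $f_1^*\gamma_r(\F^n)$ for a regulous map $f_1$.

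Proposition \ref{smoothing} gives a $k$-regulous map $f$ with $|f-f_1|<1$. The projections $f(x)$ define a bijective regulous morphism $f_1^*\gamma_r(\F^n)\to f^*\gamma_r(\F^n)$. It is an isomorphism by \cite[Proposition 4.4]{KZ}.

For optimality, let $j=\lfloor d/d(\F)\rfloor$ and $X=\PP^j(\F)\times\PP^{d-jd(\F)}(\R)$. Let $\xi$ be the sum of the tautological $\F$-line bundle of the first factor and a trivial bundle of rank $r-1$. If $\xi\oplus\zeta$ is trivial, then $w_{jd(\F)}(\zeta_\R)\neq0$, so $\zeta$ has rank at least $j$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $X\subset\R^m$ be a compact affine regulous variety, and $\xi$ a topological $\F$-vector bundle of rank $r$ on $X$. Put $n=r+\lfloor\dim X/d(\F)\rfloor$. The following are equivalent:
\begin{enumerate}[label={\upshape(\alph*)}]
\item $\xi$ admits a regulous structure.
\item For every $k\geq0$, there is a $k$-regulous map $f\colon X\to\G_r(\F^n)$ such that $\xi$ is topologically isomorphic to $f^*\gamma_r(\F^n)$.
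\item $w_i(\xi_\R)\in\Hreg^i(X)$ for all $i$.
\end{enumerate}
If $X$ is a nonsingular real algebraic variety, then {\upshape(c)} says that the Stiefel--Whitney classes of $\xi_\R$ are algebraic.
\end{theorem}

\begin{proof}
Theorem \ref{sharp} shows that (a) implies (b). Regulous classes are preserved by regulous maps, so (b) implies (c). Assume (c), and let $g\colon X\to\G_r(\F^N)$ be a continuous classifying map for $\xi$. The ring $g^*(H^*(\G_r(\F^N)))$ is generated by the classes $w_i(\xi_\R)$, so it lies in $\Hreg^*(X)$. By Theorem \ref{approx}, $g$ is homotopic to a regulous map, which gives (a). The last assertion is Proposition \ref{test}(1).
\end{proof}

\begin{remark}
On a compact variety, a regulous structure is unique up to isomorphism \cite[Theorem 6.1]{KZ}. Theorem \ref{main} therefore identifies the isomorphism classes of regulous vector bundles with those of the topological vector bundles satisfying (c). Since (c) involves only $\xi_\R$, we recover \cite[Theorem 1.7]{KK} and \cite[Theorem 6.5]{KZ}: $\xi$ admits a regulous structure if and only if $\xi_\R$ does. One cannot allow $k=\infty$ in (b). Indeed, regulous maps of class $\sC^\infty$ on $\R^m$ are regular, and there are regulous vector bundles on tori with no algebraic structure \cite[Example 1.11]{KK}.
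\end{remark}

The first assertion of the next corollary is the conjecture of Kucharz \cite{Ku15}; see also \cite[Section 1]{KK2}.

\begin{cor}\label{multiples}
Let $X$ be a compact affine regulous variety of dimension $d$, and let $a$ be the least nonnegative integer with $2^ad(\F)\geq d$. For every topological $\F$-vector bundle $\xi$ of constant rank on $X$, the bundle $2^a\xi$ admits a regulous structure. The exponent $a$ is optimal for all $d$ and $\F$.
\end{cor}

\begin{proof}
We have $w(2^a\xi_\R)=\sum_iw_i(\xi_\R)^{2^a}$, and $w_i(\xi_\R)=0$ unless $d(\F)$ divides $i$. So every nonzero term of positive degree has degree at least $d$. Now apply Proposition \ref{test}(2) and Theorem \ref{main}.

Suppose that $a\geq1$. Put $j=2^{a-1}$ and $e=d-jd(\F)\geq1$. The hypersurface
$$C=\{x\in\R^{e+1}:(x_0^2-2)^2+x_1^2+\cdots+x_e^2=1\}$$
is compact, irreducible and nonsingular, with two connected components $C_1$, $C_2$. The class $[C_1]\in H_e(C)$ is not algebraic. Let $\xi$ be the $\F$-line bundle on $C\times\PP^j(\F)$ that is tautological over $C_1$ and trivial over $C_2$. The top Stiefel--Whitney class of $j\xi_\R$ is dual to $[C_1\times\{\text{point}\}]$, which projects to $[C_1]$. Hence $j\xi$ admits no regulous structure.
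\end{proof}

The following is \cite[Theorem 1.10]{KK} when $\F$ is $\C$ or $\Kw$. For $\F=\R$ it was left open there, even for the tori $\Sp^1\times\cdots\times\Sp^1$.

\begin{cor}\label{tori}
Let $X=X_1\times\cdots\times X_t$, where each $X_i$ is a compact real algebraic variety homotopy equivalent to a sphere of positive dimension. Then every topological $\F$-vector bundle on $X$ admits a regulous structure.
\end{cor}

\begin{proof}
Each $X_i$ has a nonzero fundamental class, so the corresponding sphere has dimension $\dim X_i$. By Proposition \ref{test}(2) and the K\"unneth formula, $\Hreg^*(X)=H^*(X)$. Theorem \ref{main} applies.
\end{proof}

\section{Noncompact varieties}

We first show that compactness is needed in Theorem \ref{main} and Corollary \ref{multiples}.

\begin{prop}\label{example}
Let $X=(\R\setminus\{0\})^e\times\Sp^2$. Let $\xi$ be the topological $\C$-line bundle whose degree on $\{t\}\times\Sp^2$ is $1$ if all $t_i$ are positive, and $0$ otherwise. If $j\xi$ admits a regulous structure, then $2^e$ divides $j$. In particular, for $e\geq2$ the bundle $2\xi$ has total Stiefel--Whitney class $1$ but admits no regulous structure.
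\end{prop}

\begin{proof}
The determinant of a regulous bundle isomorphic to $j\xi$ is a regulous line bundle $\lambda$. Its degree $D(t)$ on $\{t\}\times\Sp^2$ is $j$ on the positive orthant and $0$ elsewhere. Choose global regulous sections that generate $\lambda$, and a partition of $X$ into nonsingular strata on which $\lambda$ and these sections are algebraic. We may assume that $\lambda$ is algebraically trivial on the open stratum $U$, and that $U\subset\R^e\times\R^2$, where $\R^2$ is a stereographic chart of $\Sp^2$.

By Sard's theorem, a generic linear combination $s$ of the sections is transverse to the zero section on every stratum. Its zeros outside $U$ form a set of dimension less than $e$. So, for $t$ outside a proper algebraic subset of $\R^e$,
$$D(t)=\sum_{(t,z)\in U,\ s(t,z)=0}\operatorname{sign}J(t,z),$$
where $J$ is the Jacobian determinant of $s$ with respect to $z$. By the Hermite--Sylvester theorem, this sum is generically the signature at $t$ of a quadratic form over $\R(t_1,\ldots,t_e)$, namely the trace form weighted by $J$. After diagonalization, $D$ agrees with a finite sum of signs of nonzero polynomials, outside the zero set of one more nonzero polynomial.

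Choose $0<t_e\ll\cdots\ll t_1\ll1$. On the $2^e$ points $(\pm t_1,\ldots,\pm t_e)$, each of these polynomials has the sign of one fixed term. So the sum of its signs over these points is $0$ or $\pm2^e$. The sum of the values of $D$ is $j$, and therefore $2^e$ divides $j$.
\end{proof}

Our last goal is to show that a larger power of $2$ always suffices. Let $X\subset\R^m$ be any affine regulous variety. Fix a semialgebraic deformation retraction $\tau\colon X\to X_0$ onto a compact semialgebraic subset \cite[Corollary 9.3.7]{BCR}. We write $K$ for complex topological K-theory, and identify $K(X)$ with $K(X_0)$.

\begin{lemma}\label{SW}
Every bounded continuous semialgebraic function on $X$ is a uniform limit of polynomials in functions of the form $P/\sqrt{1+P^2}$, where $P\in\R[x_1,\ldots,x_m]$.
\end{lemma}

\begin{proof}
Let $X^*$ be the compactification of $X$ determined by the bounded continuous semialgebraic functions. By the Stone--Weierstrass theorem, it suffices to separate two distinct points $z_1,z_2\in X^*$. They lie in the closures of disjoint closed semialgebraic sets $F_1,F_2\subset X$. By the finiteness theorem \cite[Theorem 2.7.2]{BCR}, we may assume that $F_1=\{P_1\geq0,\ldots,P_t\geq0\}$ for some polynomials $P_i$. Then $\max_i(-P_i)>0$ on $F_2$. After multiplying the $P_i$ by a large positive polynomial, we have $\max_i(-P_i)\geq1$ on $F_2$ \cite[Proposition 2.6.2]{BCR}. So $z_2$ lies in the closure of $X\cap\{P_i\leq-1\}$ for some $i$, and $P_i/\sqrt{1+P_i^2}$ separates $z_1$ from $z_2$.
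\end{proof}

Let $q$ be a continuous map from $X$ into the invertible complex Hermitian matrices of some size. Its positive and negative eigenspaces form vector bundles $q^+$ and $q^-$. The class $\sg(q)=[q^+]-[q^-]\in K(X)$ is invariant under homotopy and congruence. The next lemma is a Hermitian version of a theorem of Brumfiel \cite{Br}. The device for removing square roots comes from the work of Mah\'e \cite{Ma} and Brumfiel.

\begin{lemma}\label{forms}
Let $\xi$ be a topological $\C$-vector bundle of rank $r$ on $X$. There exist $s\geq0$ and a Hermitian matrix $q$ with polynomial entries, invertible at every point of $X$, such that $\sg(q)=2^{s+1}([\xi]-r)$.
\end{lemma}

\begin{proof}
On $X_0$, write $\xi$ as the image of a continuous $t\times t$ orthogonal projection $p$. The direct sum of $2p-1$ and a constant matrix of signature $t-2r$ has class $2([\xi]-r)$. Approximate it by a polynomial matrix, compose with $\tau$, apply Lemma \ref{SW}, and clear the positive denominators. We get an invertible Hermitian matrix of the same class with entries in the ring of functions
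$$B_s=\C[x_1,\ldots,x_m,y_1,\ldots,y_s],\qquad y_j=\sqrt{1+P_j^2}.$$
It now suffices to pass from an invertible Hermitian matrix $q$ over $B_j$ to an invertible Hermitian matrix $q'$ over $B_{j-1}$ with $\sg(q')=2\sg(q)$.

Multiplying by a positive polynomial, we may assume that $q^2>1$. Put $y=y_j$. Write $q=q_0+yq_1$ with $q_0$, $q_1$ Hermitian over $B_{j-1}$, and put $\tilde q=q_0-yq_1$. Consider
$$M_+=\begin{pmatrix}q&1\\1&yq\end{pmatrix},\qquad M_-=\begin{pmatrix}\tilde q&1\\1&-y\tilde q\end{pmatrix}.$$
For $0\leq\theta\leq1$, the matrices $yq^2-\theta^2$ and $\theta^2y\tilde q^2+1$ are invertible. So we can shrink to zero the off-diagonal blocks of $M_+$, and the diagonal blocks of $M_-$, through invertible matrices. Hence $\sg(M_+)=2\sg(q)$ and $\sg(M_-)=0$. The substitution $(u,v)\mapsto(u+yv,u-yv)$ shows that $M_+\oplus M_-$ is congruent to
$$q'=\begin{pmatrix}M_++M_-&y(M_+-M_-)\\y(M_+-M_-)&y^2(M_++M_-)\end{pmatrix},$$
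whose entries lie in $B_{j-1}$.
\end{proof}

Let $\widehat X$ be the compactification of $X$ determined by the bounded regulous functions. These functions extend to $\widehat X$ and are dense among the continuous functions on $\widehat X$. They include the coordinates of the inverse stereographic projection of $\R^m$, so $X$ is a dense open subspace of $\widehat X$.

\begin{lemma}\label{extension}
Let $q$ be a Hermitian $n\times n$ matrix with polynomial entries, invertible on $X$, such that $q^+$ has constant rank. Then $2^l[q^+]$ lies in the image of $K(\widehat X)\to K(X_0)$ for some $l$.
\end{lemma}

\begin{proof}
We begin with two observations. For a Hermitian matrix $a$, put
$$u(a)=(1+ia)(1-ia)^{-1}=\exp(2i\arctan a).$$
If $a$ is a regulous Hermitian matrix on $X$, then $u(a)$ is regulous and unitary, so it extends continuously to $\widehat X$. Moreover, $u(LaL^*)$ depends only on $u=u(a)$ and $L$, through a continuous function on $\mathrm{U}(n)\times\mathrm{GL}_n(\C)$. Indeed,
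\begin{equation}\label{cayley}
u(LaL^*)=(R+S)(R-S)^{-1},\qquad R=(L^*)^{-1}(u+1),\quad S=L(u-1).
\end{equation}
For every unitary $u$, the matrix $R^*S=u-u^*$ is skew-Hermitian. Thus $|(R-S)v|^2=|Rv|^2+|Sv|^2$, and $R-S$ is invertible.

The second observation is that each $z\in\widehat X$ has an open neighborhood $O$ with a homotopy $L_t\colon O\to\mathrm{GL}_n(\C)$, such that $L_0=1$ and $L_1qL_1^*$ is diagonal on $O\cap X$. To see this, consider the real line spanned by the exterior power $\Lambda^jq(x)$, for $1\leq j\leq n$. It defines a regulous map from $X$ into a real projective space, and this map extends to $\widehat X$. Its value at $z$ is spanned by a nonzero Hermitian form on $\Lambda^j\C^n$. Such a form is nonzero on a generic decomposable vector $v_1\wedge\cdots\wedge v_j$; otherwise, by polarization in each $v_i$, it would vanish identically. So, after a constant change of basis, the leading principal $j\times j$ minor of $q$ is nonzero near $z$, and the ratio of any $j\times j$ minor to it extends continuously near $z$, for every $j$. These ratios include the entries of the unipotent triangular matrix $L$ in the factorization $q=LDL^*$ with $D$ diagonal. The unipotent triangular group is contractible and $\mathrm{GL}_n(\C)$ is connected, so the observation follows.

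Cover $\widehat X$ by such neighborhoods $O_1,\ldots,O_l$. Choose bounded regulous functions $h_j$ such that the sets $\{h_j\geq1\}$ cover $\widehat X$ and $C_j=\{h_j\geq-1\}\subset O_j$. Put
$$g_j=\frac{h_j}{\max(1,|h_j|)},\qquad g_I=\prod_{j\in I}g_j\quad\text{for }I\subset\{1,\ldots,l\}.$$
Let $\chi\colon\widehat X\to[0,1]$ be continuous, equal to $0$ on $X_0$ and to $1$ outside a compact subset of $X$. The matrix $g_Iq$ is a regulous matrix times a positive continuous function on $\widehat X$. By \eqref{cayley}, $u_I=u(\chi g_Iq)$ extends continuously to $\widehat X$. It thus defines a class $[u_I]$ in the group $K^{-1}(\widehat X,X_0)$ of homotopy classes of maps $(\widehat X,X_0)\to(\mathrm{U}(\infty),1)$. Let $\Delta$ be the subgroup of classes represented by maps into $\mathrm{U}(1)$. The determinant is a projection onto $\Delta$.

The matrices $u_I$ commute with each other, and at every point some $g_j$ equals $1$. Hence $\prod_Iu_I^{(-1)^{|I|}}=1$, which gives
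\begin{equation}\label{alternating}
\sum_I(-1)^{|I|}[u_I]=0.
\end{equation}
Now let $j\notin I$, and put $q_t=L_tqL_t^*$ on $O_j\cap X$. By \eqref{cayley}, the product $u(\chi g_Iq_t)\,u(\chi g_jg_Iq_t)$ extends continuously to $O_j\times[0,1]$. It equals $1$ outside the compact set $C_j$, because $g_j=-1$ there. Extending it by $1$, we get a homotopy relative to $X_0$ from $u_Iu_{I\cup\{j\}}$ to a diagonal matrix. So $[u_I]+[u_{I\cup\{j\}}]\in\Delta$. Thus $[u_I]\equiv(-1)^{|I|}[u_\emptyset]$ modulo $\Delta$, and \eqref{alternating} gives $2^l[u_\emptyset]\in\Delta$.

Let $p$ be the orthogonal projection onto $q^+$, and put $b=p-\pi^{-1}\arctan(\chi q)$. We could assume from the start that $q^2>1$. Where $\chi=1$, the matrix $b$ is obtained from $q$ by applying the function $t\mapsto\mathbf{1}_{t>0}-\pi^{-1}\arctan t$ on $\{|t|\geq1\}$. This function tends to $1/2$ at both $+\infty$ and $-\infty$, so it is a continuous function of $u(t)$ on a closed arc of the unit circle. Hence $b$ extends continuously to $\widehat X$. We have $b=p$ on $X_0$, and $\exp(2\pi ib)=u_\emptyset^{-1}$.

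In the exact sequence
$$K(\widehat X)\to K(X_0)\xrightarrow{\ \partial\ }K^{-1}(\widehat X,X_0),$$
the class $\partial[p]$ is represented, up to sign, by $\exp(2\pi ib)$ for any Hermitian extension $b$ of $p$ \cite[Section 9.3]{Bl}. Thus $\partial[q^+]=\pm[u_\emptyset]$. Since $\tr b$ is a constant integer on $X_0$, the map $\det u_\emptyset=\exp(-2\pi i\tr b)$ is null homotopic relative to $X_0$. Together with $2^l[u_\emptyset]\in\Delta$, this gives $2^l\partial[q^+]=0$, as required.
\end{proof}

\begin{lemma}\label{squares}
A regulous function that is positive on $X$ is a sum of squares of regulous functions.
\end{lemma}

\begin{proof}
The graph $\Gamma\subset\R^{m+1}$ of the function is closed and constructible. Write its complement as a finite union of sets $\sZ(P_j)\setminus\sZ(Q_j)$, with polynomials $P_j$, $Q_j$. By \cite[Proposition 2.6.4]{BCR}, for large $M$ there are regulous functions $w_j$ on $\Gamma$ with $Q_j^M=P_jw_j$. Regard the $w_j$ as new variables. These equations then define an algebraic set $V$ whose projection has image $\Gamma$ and admits a regulous section. The coordinate $x_{m+1}$ is positive on $V$. By the Positivstellensatz \cite[Corollary 4.4.3]{BCR}, it is a sum of squares of regular functions on $V$. Compose these functions with the section.
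\end{proof}

\begin{theorem}\label{noncompact}
Let $X$ be any affine regulous variety, and $\xi$ a topological $\F$-vector bundle of constant rank on $X$. Then $2^N\xi$ admits a regulous structure for some $N$.
\end{theorem}

\begin{proof}
We have $(\C\otimes_\R\xi)_\R\cong2\xi$ if $\F=\R$, and $\Kw\otimes_\C\xi\cong2\xi$ if $\F=\Kw$. So we may assume that $\F=\C$, and that $\xi$ has rank $r\geq1$. Call two bundles stably equivalent if they become isomorphic after adding trivial bundles, possibly of different ranks.

Let $q$ be given by Lemma \ref{forms}. Then $q^+$ has constant rank, and $2q^+$ is stably equivalent to $2^{s+1}\xi$. By Lemma \ref{extension}, there is a bundle $\eta$ on $\widehat X$ such that $\eta|_X$ is stably equivalent to $2^{N_1}\xi$ for some $N_1$. The rank of $\eta$ is constant, since $X$ is dense. So $\eta$ is induced by a continuous map $e\colon\widehat X\to Y=\G_{r'}(\C^{n'})\subset E$.

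For small $\varepsilon>0$, put
$$P(a)=\varepsilon-|a^2-a|^2-(\tr a-r')^2\quad\text{for }a\in E.$$
The set $\{P\geq0\}$ is a compact neighborhood of $Y$ that retracts onto $Y$. Choose a bounded regulous map $g\colon X\to E$ close to $e$, so that $P\circ g>0$. By Lemma \ref{squares}, $P\circ g=|h|^2$ for a regulous map $h\colon X\to\R^t$. Then $\varphi=(g,h)$ is a regulous map from $X$ into the compact algebraic set
$$T=\{(a,v)\in E\times\R^t:P(a)=|v|^2\}.$$
Let $\theta$ be the bundle on $T$ induced by the retraction onto $Y$. Then $\varphi^*\theta\cong\eta|_X$.

Take $N_2$ large and put $N=N_1+N_2$. The bundle $2^{N_2}\theta$ has total Stiefel--Whitney class $1$. Since $2^Nr>\dim T$, it is stably equivalent to a bundle $\theta'$ of rank $2^Nr$. By Theorem \ref{main}, $\theta'$ admits a regulous structure, and so does $\varphi^*\theta'$. The bundles $\varphi^*\theta'$ and $2^N\xi$ are stably equivalent and have the same rank, which exceeds $\dim X$. Hence they are isomorphic.
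\end{proof}

\end{document}
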